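\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\A}{\mathfrak A}
\newcommand{\hh}{\mathsf h}
\newcommand{\1}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
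\DeclareMathOperator{\im}{Im}

\title{On the Gross--Pitaevskii limit of Bose--Fermi mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a Bose--Einstein condensate and a degenerate Fermi gas in three dimensions, with repulsive boson--fermion and boson--boson forces whose range is of the order of their scattering length. In the regime of light and numerous bosons found by C\'ardenas, Miller and Pavlovi\'c, we derive from the many-body Schr\"odinger equation a Vlasov equation coupled by contact terms to a Gross--Pitaevskii equation. The coupling constants are given by the two scattering lengths, and the potentials need not be small. For all times, every limit of the reduced density matrices is an average of finite energy weak solutions. As long as the limiting system has a regular solution, the reduced density matrices converge to it. We construct regular solutions for short times, for smooth distributions and for sharp Fermi surfaces with smooth Fermi momentum.

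\smallskip
\noindent\textbf{Keywords.} Bose--Fermi mixtures, Gross--Pitaevskii regime, Vlasov equation, scattering length.
\end{abstract}

\maketitle

\section{Introduction}

We consider $M$ spinless fermions and $N$ spinless bosons in $\R^3$. The Hilbert space is $\mathscr H=L^2_a(\R^{3M})\otimes L^2_s(\R^{3N})$, and the state $\psi_t=e^{-itH}\psi_0$ evolves with
\begin{equation}\label{H}
H=\sum_{i=1}^M-\e\Delta_{x_i}+\sum_{j=1}^N-\Delta_{y_j}+\sum_{i,j}V_M(x_i-y_j)+\sum_{j<k}W_N(y_j-y_k).
\end{equation}
The parameters and the potentials scale as
\begin{equation}\label{scaling}
M=\e^{-3},\qquad N=\e^{-4},\qquad V_M=M^2V(M\,\cdot),\qquad W_N=N^2W(N\,\cdot),
\end{equation}
where $1/\e$ is a large integer. The functions $V$ and $W$ are bounded, nonnegative, radial and compactly supported. We assume $V\neq0$ and allow $W=0$.

For $W=0$, the operator $\e H$ is the Hamiltonian of C\'ardenas, Miller and Pavlovi\'c \cite{CMP}, with $\hbar=\e$, masses $m_F=1/2$ and $m_B=\hbar/2$, and coupling $\lambda=1/N$. Their fixed potential is replaced here by $M^3V(M\,\cdot)$. This is the Gross--Pitaevskii scaling: collisions are rare and strong, as they are in a dilute atomic gas.

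\subsection{Historical background on single species systems}
For bosons alone, the time-dependent Gross--Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY09,ESY10}. Other proofs, with rates of convergence, are due to Pickl \cite{Pickl}, to Benedikter, de Oliveira and Schlein \cite{BOS} and to Brennecke and Schlein \cite{BS}. In this regime the particles are strongly correlated at short distances. Because of these correlations, the coupling constant is given by the scattering length and not by the integral of the potential. Mixtures of two condensates are treated in \cite{MNO,Olg}.

For fermions alone, the Vlasov equation was derived by Narnhofer and Sewell \cite{NS} and by Spohn \cite{Spohn}. Quantitative results were obtained in \cite{BPS} for smooth potentials, and in \cite{CLS} for mixed states and some inverse powers. In these works the potential does not concentrate as the particle number grows.

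\subsection{Bose--Fermi mixtures}
Experiments on cold mixtures, such as \cite{Yan}, are performed with short range forces. The standard model for their collisionless dynamics couples a Vlasov equation to a Gross--Pitaevskii equation through contact terms, see for instance \cite{LH,MYS}. In our units it reads
\begin{equation}\label{VGP}
\begin{cases}
\partial_tf+2v\cdot\nabla_xf-g\nabla|\vp|^2\cdot\nabla_vf=0,\\
i\partial_t\vp=-\Delta\vp+g\rho\,\vp+g_B|\vp|^2\vp,
\end{cases}
\qquad \rho=\int f\,dv,\quad g=4\pi\mathfrak a,\quad g_B=8\pi\mathfrak b .
\end{equation}
Here $\mathfrak a$ and $\mathfrak b$ are the scattering lengths of $-\Delta+V$ and $-2\Delta+W$. We call \eqref{VGP} the \emph{Vlasov--Gross--Pitaevskii system}.

The closest earlier work is \cite{CMP}. Its authors identified the relation \eqref{scaling} between the particle numbers and the mass ratio, in which the fermions become classical while the bosons do not. For a fixed smooth potential and no boson--boson force, they derived a Vlasov--Hartree system. They also pointed out that the physics literature uses contact interactions and includes intraspecies forces. The Vlasov--Hartree system has since been studied as a PDE, with Coulomb and inverse power kernels, by Cavanagh \cite{Cav1,Cav2} and by Huang and Xie \cite{HX}. Short range potentials appear in the spectral analysis of \cite{CMMP}. There the boson--fermion coupling is perturbative, and the number of fermions is sent to infinity before the potentials are rescaled.

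In this paper we derive \eqref{VGP} from \eqref{H}. To our knowledge this is the first derivation of a contact model for the dynamics of a Bose--Fermi mixture, and the first in which the boson--fermion scattering length emerges. The result cannot be reached by letting the kernel in the Vlasov--Hartree system tend to a delta function. That procedure gives the coupling $\int V$, which is strictly larger than $4\pi\mathfrak a$.

\subsection{Organization of this paper}
Section \ref{s:main} states the results. Section \ref{s:prel} contains a priori bounds and introduces the macroscopic observables. Their time derivatives are computed in Section \ref{s:bos} for the bosons and in Section \ref{s:fer} for the fermions. Theorem \ref{thm1} is proved in Section \ref{s:lim} and Theorem \ref{thm2} in Section \ref{s:ws}. Appendix \ref{a:pde} constructs regular solutions, and Appendix \ref{a:data} treats the initial state.

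\section{Main Results}\label{s:main}

\emph{Notations.} We write $\|\cdot\|_p$ for Lebesgue norms, $\|\cdot\|_{\rm tr}$ for the trace norm, and $\hat h(v)=\int h(x)e^{-iv\cdot x}dx$. The constants in $\les$ do not depend on $\e$, and $o(1)$ refers to $\e\to0$ with all other parameters fixed. The one-particle reduced density matrices of $\psi_t$ are $\gamma_F(t)$ and $\gamma_B(t)$, with traces $M$ and $N$. The Wigner function of the fermions is
\[
f^\e_t(x,v)=\Big(\frac{\e}{2\pi}\Big)^3\int\gamma_F\Big(t;x+\frac{\e s}2,x-\frac{\e s}2\Big)e^{-is\cdot v}\,ds .
\]
The Pauli principle $0\le\gamma_F\le1$ gives $\|f^\e_t\|_2^2\le(2\pi)^{-3}$. Every weak limit $f$ of such functions satisfies $0\le f\le(2\pi)^{-3}$ and $\int f\le1$, see \cite{LP}.

\subsection{The effective equation}
For a distribution $f$ with density $\rho$, and an operator $\gamma\geq0$ with density $n(x)=\gamma(x,x)$, put
\[
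\mathcal E(f,\gamma)=\int|v|^2f+\Tr(-\Delta\gamma)+g\int\rho\,n+\frac{g_B}2\int n^2 .
\]
We write $\mathcal E(f,u)$ if $\gamma=|u\ra\la u|$. The initial data will satisfy
\begin{equation}\label{data}
0\le f_0\le(2\pi)^{-3},\qquad\int f_0=1,\qquad\|\vp_0\|_2=1,\qquad E_0:=\mathcal E(f_0,\vp_0)<\infty .
\end{equation}

\begin{definition}
A \emph{weak solution} on $[0,T]$ is a distributional solution $(f,u)$ of \eqref{VGP} with initial data $(f_0,\vp_0)$ such that $f$ is weakly continuous in time, $u\in C([0,T];L^2)$, and for all $t$
\[
0\le f_t\le(2\pi)^{-3},\qquad\int f_t\le1,\qquad\mathcal E(f_t,u_t)\le E_0 .
\]
A solution $(f,\vp)$ is \emph{regular} if $\partial_t^k\vp\in L^\infty([0,T];H^{4-2k})$ for $k=0,1,2$, and $f_t$ is the transport of a compactly supported $f_0$ by the flow of $(2v,-g\nabla|\vp|^2)$.
\end{definition}

For a weak solution, $\rho$ is bounded in $L^1\cap L^{5/3}$ and $\nabla|u|^2$ in $L^1\cap L^{3/2}$, so all terms in \eqref{VGP} make sense. A regular solution conserves $\mathcal E$ and is therefore a weak solution. Its distribution $f$ may be discontinuous.

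\begin{proposition}[Local existence]\label{p:lwp}
Assume \eqref{data} and $\vp_0\in H^4$. Suppose that $f_0\in C_c^\infty(\R^6)$, or that
\begin{equation}\label{ball}
f_0(x,v)=(2\pi)^{-3}\,\1\big(|v-\mathbf v_0(x)|\le r(x)\big)\qquad\text{with }r\ge0\text{ and }r,\mathbf v_0\in C_c^\infty .
\end{equation}
Then there is a regular solution on $[0,T]$ for some $T>0$.
\end{proposition}

\subsection{The Gross--Pitaevskii limit}
As in \cite{CMP}, the initial state is a Slater determinant times a condensate. No commutator bounds are needed.

\begin{assumption}\label{ass}
The pair $(f_0,\vp_0)$ satisfies \eqref{data} and $\vp_0\in H^2$. The initial state is $\psi_0=\psi_F\otimes\vp_0^{\otimes N}$, where $\psi_F$ is a Slater determinant with
\[
f_0^\e\rightharpoonup f_0\ \text{ in }L^2(\R^6),\qquad M^{-1}\Tr\big(-\e^2\Delta\,\gamma_F(0)\big)\to\int|v|^2f_0 .
\]
\end{assumption}

Such determinants exist for every $f_0$ in \eqref{data}. One fills finitely many boxes in phase space with smoothly truncated plane waves and uses a diagonal argument.

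\begin{theorem}[The limit for all times]\label{thm1}
Let Assumption \ref{ass} hold and let $T>0$. Every sequence $\e\to0$ has a subsequence with the following property. There is a probability measure $\mathbb P$ on weakly continuous paths $t\mapsto(f_t,|u_t\ra\la u_t|)$, concentrated on weak solutions $(f,u)$ of \eqref{VGP}, such that for every $t\in[0,T]$
\[
\frac{\gamma_B(t)}N\to\int|u_t\ra\la u_t|\,d\mathbb P\ \text{ in trace norm},\qquad f^\e_t\rightharpoonup\int f_t\,d\mathbb P\ \text{ in }L^2(\R^6).
\]
\end{theorem}

\begin{theorem}[Convergence to regular solutions]\label{thm2}
Let Assumption \ref{ass} hold, and let $(f,\vp)$ be a regular solution on $[0,T]$. Then it is the only weak solution with these initial data, and for every $t\in[0,T]$
\[
\Big\|\frac{\gamma_B(t)}N-|\vp_t\ra\la\vp_t|\Big\|_{\rm tr}\to0,\qquad f^\e_t\rightharpoonup f_t\ \text{ in }L^2(\R^6)\qquad\text{as }\e\to0 .
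\]
If $f_0$ takes only the values $0$ and $(2\pi)^{-3}$, then $f_t^\e\to f_t$ strongly in $L^2$.
\end{theorem}

\begin{remark}[Correlated initial data]
The energy per boson of the product state $\psi_0$ does not converge to $E_0$, since it involves $\int V$ and $\int W$. The dynamics is nevertheless governed by the scattering lengths, as was observed for bosons in \cite{ESY10}. The proofs use only the two properties of $\psi_0$ listed in Lemma \ref{l:data}. They therefore apply to correlated initial states with those properties.
\end{remark}

\begin{remark}[What is not proved]
We obtain no rate of convergence. We construct regular solutions only for short times, and not for Thomas--Fermi profiles whose Fermi momentum $r$ has a square root edge. Theorem \ref{thm1} covers such profiles for all times, but Theorem \ref{thm2} is then conditional on the existence of a regular solution.
\end{remark}

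\subsection{Strategy of the proofs}
A boson moves among scatterers of total capacity of order one. We treat it with oscillating test functions, as in the homogenization theory of Cioranescu and Murat \cite{CM}. The same test functions give the sharp lower bound on the energy.

The fermions are the main difficulty. Each of them feels a potential of size $N/M=1/\e$, so the force appears only after a cancellation in a commutator. Semiclassical calculus does not give this cancellation, because the potential has range $\e^3$, far below the wavelength $\e$. We dress the fermionic observables with Jastrow factors, in the spirit of \cite{Dyson,ESY10,Pickl}. This reduces the force to a bounded fermionic density times a bosonic gradient. That product is not weakly continuous. Its high frequency part, however, oscillates in time, and we remove it by a normal form in the sense of \cite{Shatah}.

The macroscopic observables commute in the limit, which produces a Liouville equation for a measure on pairs $(f,\gamma)$. The superposition principle turns this measure into a measure on weak solutions. This step follows the approach of \cite{AN,AL} to mean-field bosons. Finally, we prove weak--strong uniqueness with a relative energy. The relative energy loses a derivative, which a second normal form recovers.

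\section{Preliminaries}\label{s:prel}

\subsection{The scattering solutions}
For $\mu\in[1,2]$ let $w_\mu$ solve $(-\mu\Delta+V)(1-w_\mu)=0$ and vanish at infinity. It is radial and nonincreasing, and $w_\mu=a_\mu/|x|$ for large $|x|$. Uniformly in $\mu$,
\[
1-w_\mu\ge c>0,\qquad w_\mu\simeq(1+|x|)^{-1},\qquad|\nabla w_\mu|\les(1+|x|)^{-2}.
\]
The number $a_\mu$ is continuous in $\mu$, and $\mathfrak a=a_1$. Define $\tilde w_2$ and $\mathfrak b$ in the same way from $-2\Delta+W$.

Fix $\chi=\chi_0^2$, where $\chi_0\in C_c^\infty(B(0,1))$ is radial, $0\le\chi_0\le1$, and $\chi_0=1$ on $B(0,1/2)$. Let $u_*=(4\pi)^{-1}\Delta(\chi/|x|)$ for $x\ne0$. This function extends smoothly by zero to the origin, and $\int u_*=1$. Put
\[
w(x)=\chi(x/\e)\,w_{1+\e}(Mx),\qquad\tilde w(x)=\chi(x/\e)\,\tilde w_2(Nx).
\]
For small $\e$, with $g_\e=4\pi(1+\e)a_{1+\e}\to g$,
\begin{equation}\label{scat}
\big(-(1+\e)\Delta+V_M\big)(1-w)=U:=g_\e u_*(\cdot/\e),\qquad(-2\Delta+W_N)(1-\tilde w)=\e g_Bu_*(\cdot/\e).
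\end{equation}
With $\kappa(x)=\e(|x|+\e^3)^{-1}\1(|x|\le\e)$ we have
\begin{equation}\label{wb}
0\le w\les\e^2\kappa,\qquad|\nabla w|\les\e\kappa^2,\qquad|\nabla w|^2\les w\kappa^3 .
\end{equation}
The last bound uses that $\chi$ is a square.

\subsection{A priori bounds}
Put $\K=1+H/N$, $\|\psi\|_\K^2=\la\psi,\K\psi\ra$ and $P_E=\1(H\le EN)$. We often single out the boson $y=y_1$ and view $\psi$ as an element of $L^2(\R^3;\mathscr H')$. Primes refer to the system of the fermions and the other $N-1$ bosons, with the same potentials and with $\K'=1+H'/N$. All estimates below hold for that system too. We have
\[
H=H'-\Delta_y+\V,\qquad\V=\V_F+\V_B,\qquad\V_F=\sum_iV_M(y-x_i),\qquad\V_B=\sum_{k\ge2}W_N(y-y_k),
\]
and $\int\V\,dy\les1$ for every configuration. By symmetry,
\begin{equation}\label{Knorm}
\|\psi\|_\K^2=\|\psi\|^2+\e^2\|\nabla_{x_1}\psi\|^2+\|\nabla_y\psi\|^2+\la\psi,(\V_F+\tfrac12\V_B)\psi\ra .
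\end{equation}
Since $\K'\le\K$, we also have $\|(1-P'_{E'})\psi\|\le E'^{-1/2}\|\psi\|_\K$. An operator on $L^2(\R^3;\mathscr H')$ is identified with its compression to $\mathscr H$. Compression commutes with $[H,\cdot]$.

Fix $0\le\vartheta\in C_c^\infty$ with $\vartheta\ge1$ on $B(0,2)$. Define a function of the particle positions by
\[
\Theta=1+\|\rho^\e\|_{5/3}+\e^{1/2}\|n^\e\|_2,\qquad\rho^\e=\sum_i\vartheta\Big(\frac{\cdot-x_i}\e\Big),\qquad n^\e=\e\sum_j\vartheta\Big(\frac{\cdot-y_j}\e\Big).
\]

\begin{lemma}\label{l:ap}
Let $\la\cdot\ra$ be the expectation in a unit vector $\psi\in\Ran P_E$, and let $F\ge0$ be supported in $B(0,2\e)$. Then, with constants depending on $E$,
\begin{equation}\label{ap}
\la\Theta\ra\les1,\qquad\sum_i\la F(x_i-y_1)\ra\les\e^{-2}\|F\|_{3/2},\qquad\la F(y_1-y_2)\ra\les\e^{2/3}\|F\|_{3/2}.
\end{equation}
For $F_0(x)=(|x|+\e^4)^{-2}\1(|x|\le2\e)$ we have, uniformly in $\psi$,
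\begin{equation}\label{pairs}
\la F_0(x_1-x_2)+F_0(x_1-y_1)+F_0(y_1-y_2)\ra=o(1).
\end{equation}
\end{lemma}

\begin{proof}
Split $\R^3$ into cubes $c$ of side $r$, and let $n_c$ be the number of fermions in $c$. The $n$ lowest Neumann eigenvalues of a cube add up to at least a constant times $r^{-2}(n-1)^{5/3}$. As in \cite{DL}, it follows that
\begin{equation}\label{excl}
\sum_c(n_c-1)_+^{5/3}\les r^2\sum_i-\Delta_{x_i}.
\end{equation}
Take $r=\e$, and let $m_c$ be the fraction of the bosons in $c$. Then $\|\rho^\e\|_p^p\simeq\e^3\sum n_c^p$, so $\|\rho^\e\|_{5/3}^{5/3}\les\K$ by \eqref{excl}. By Hardy's inequality,
\[
\e\|n^\e\|_2^2\simeq\e^{-2}\sum m_c^2\les\e^2+N^{-2}\sum_{j\ne k}|y_j-y_k|^{-2}\les\K .
\]
Hence $\Theta\les\K$. Moreover $|\nabla_{x_i}\Theta|\les\e^{4/5}$ and $|\nabla_{y_j}\Theta|\les\e^2$. The IMS formula gives
\begin{equation}\label{ims}
\|\Theta^{1/2}\psi\|_\K^2\le\re\la\Theta\psi,\K\psi\ra+o(1)\les\|\psi\|_\K\|\K\psi\|_\K+o(1)\les1 .
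\end{equation}
In particular $\la\Theta\ra+\|\Theta^{1/2}\nabla_{y_1}\psi\|^2\les1$.

Each translate of $F$ meets a bounded number of cubes. Using $\|\rho^\e\|_1\les1$ and $\sum m_c=1$, we get
\begin{align*}
\Big\|\sum_iF(x_i-\cdot)\Big\|_{3/2}&\les\Big(\sum n_c^{3/2}\Big)^{2/3}\|F\|_{3/2}\les\e^{-2}\Theta\|F\|_{3/2},\\
\Big\|\frac1N\sum_{k\ge2}F(\cdot-y_k)\Big\|_{3/2}&\les\Big(\sum m_c^2\Big)^{1/3}\|F\|_{3/2}\les\e^{2/3}\Theta\|F\|_{3/2}.
\end{align*}
The left sides do not depend on $y_1$. The H\"older and Sobolev inequalities in $y_1$ now give \eqref{ap}.

Since $\|F_0\|_{3/2}\les|\log\e|$, the last two terms in \eqref{pairs} are $o(1)$. For the first, let $r\le2\e$. Two points at distance at most $r$ share a cube in one of eight shifted grids of side $2r$. In these grids $n_c\les\e^{-9/5}\Theta$, so that $n_c(n_c-1)\les\e^{-3/5}\Theta\,(n_c-1)_+^{5/3}$. We apply \eqref{excl} to $\Theta^{1/2}\psi$ and use \eqref{ims}:
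\[
\la\1(|x_1-x_2|\le r)\ra\les M^{-2}\e^{-3/5}r^2\e^{-5}=\e^{2/5}r^2 .
\]
A dyadic sum over $\e^4\le r\le2\e$ gives $\la F_0(x_1-x_2)\ra\les\e^{2/5}|\log\e|$.
\end{proof}

\subsection{Macroscopic observables}
Write $\dG(T)=\sum_iT_i$ for a one-fermion operator $T$. For $\zeta,h,h',\alpha,\alpha'\in C_c^\infty(\R^3)$ put
\[
h_z=\e^{-3/2}h\Big(\frac{\cdot-z}\e\Big),\qquad T_z=|h_z\ra\la h'_z|,\qquad b=|\alpha\ra\la\alpha'| .
\]
We consider the observables
\begin{equation}\label{gen}
A_F(\zeta,h,h')=\int\zeta(z)\,\dG(T_z)\,dz,\qquad A_B(b)=\frac1N\sum_jb_j,\qquad\frac1M\sum_i\zeta(x_i),\qquad\frac1N\sum_j\zeta(y_j).
\end{equation}
We have $A_F=M^{-1}\dG(a_\e)$, where $a_\e$ has the kernel $\e^{-3}\int\zeta(x-\e\eta)h(\eta)\overline{h'(\eta-(x-x')/\e)}\,d\eta$. By Schur's test, $a_\e$ differs by $O(\e)$ in norm from the Weyl quantization of $\zeta(x)\hat h(v)\overline{\hat h'(v)}$. Direct differentiation gives
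\begin{equation}\label{transport}
[-\e\Delta,T_z]=\dv_z\mathbf T_z,\qquad\mathbf T_z=|(\nabla h)_z\ra\la h'_z|-|h_z\ra\la(\nabla h')_z| .
\end{equation}

Consider the $C^*$-algebra of bounded sequences of operators, indexed by $\e$, modulo sequences that tend to zero in norm. Let $\A$ be the unital $C^*$-subalgebra generated by \eqref{gen} and $\K^{-1}$. It is separable, and it contains $A_B(b)$ for every compact $b$.

\begin{lemma}
The algebra $\A$ is commutative.
\end{lemma}

\begin{proof}
The operators \eqref{gen} are averages of bounded one-body operators, so their commutators are $O(1/M)$. To treat $\K^{-1}$, it suffices to show $|\la\Phi,[H,A]\Phi'\ra|\le o(N)\|\Phi\|_\K\|\Phi'\|_\K$ for each $A$ in \eqref{gen}. For the last two this is immediate. For $A_B$ it follows from $\|\V^{1/2}b\|\les1$. For $A_F$ the kinetic term is bounded by \eqref{transport}. With $\mathsf v=\sum_jV_M(\cdot-y_j)$, the Pauli principle bounds the potential term by
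\[
M^{-1}|\la\Phi,\dG(\mathsf va_\e)\Phi'\ra|\le M^{-1}\|\dG(\mathsf v)^{1/2}\Phi\|\,\sup_{y_1,\dots,y_N}\|\mathsf v^{1/2}a_\e\|_{\rm HS}\,\|\Phi'\|\les\frac NM\|\Phi\|_\K\|\Phi'\|,
\]
and its adjoint is bounded in the same way.
\end{proof}

Thus $\A=C(\Omega)$ for a compact metric space $\Omega$, and $\limsup_\e\|A\|=\max_\Omega|A|$. Define the energy $e:\Omega\to[0,\infty]$ by $\K^{-1}(\omega)=(1+e(\omega))^{-1}$.

Let $e(\omega)<\infty$. For any finite family in $\A$, the sum $\sum|A_l-A_l(\omega)|^2$ is not invertible. A diagonal argument therefore gives a subsequence of $\e$ and unit vectors $\psi\in\Ran P_{e(\omega)+1}$ with
\begin{equation}\label{eig}
\|(A-A(\omega))\psi\|\to0\quad\text{for all }A\in\A,\qquad\la\psi,H\psi\ra/N\to e(\omega).
\end{equation}
Let $f_\omega$ and $\gamma_\omega$ be weak limits of the Wigner function and of $\gamma_B/N$ for these vectors, and let $\rho_\omega$ and $n_\omega$ be their densities. Their kinetic energies are at most $e(\omega)$. Since the kinetic energy is bounded, no mass escapes to infinite momentum. The values at $\omega$ of the four observables \eqref{gen} are therefore
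\begin{equation}\label{values}
\int\zeta\,\hat h\,\overline{\hat h'}\,f_\omega,\qquad\Tr(b\gamma_\omega),\qquad\int\zeta\rho_\omega,\qquad\int\zeta n_\omega .
\end{equation}
So $\omega$ determines $(f_\omega,\gamma_\omega)$, and it is determined by $(f_\omega,\gamma_\omega,e(\omega))$.

\begin{definition}\label{d:der}
A self-adjoint $A\in\A$ \emph{has the derivative} $d(\omega)$ if the following holds for every $E$, with $P=P_E$. There are $\e$-dependent operators $\tilde A_m$ on $\Ran P$ and elements $D_m\in\A$ such that
\[
\lim_{m\to\infty}\limsup_{\e\to0}\Big(\|\tilde A_m-PAP\|+\|i[H,\tilde A_m]-PD_mP\|\Big)=0,
\]
and $D_m(\omega)\to d(\omega)$ pointwise and boundedly on $\{e\le E+1\}$.
\end{definition}

\section{The Bosons}\label{s:bos}

In this section $z$ runs over the scatterers $x_1,\dots,x_M,y_2,\dots,y_N$ seen by the boson $y$. Put $m_z=1/M$ for a fermion and $m_z=1/N$ for a boson. Let $w_z(y)$ be $w(y-z)$ or $\tilde w(y-z)$ accordingly. Let $\V_z$ and $U_z$ be the corresponding potential and right side in \eqref{scat}. Put $S=\sum_zw_z$. For every configuration,
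\begin{equation}\label{Ssmall}
\|S\|_{L^2(dy)}+\|\nabla S\|_{L^{6/5}(dy)}\les\e^{1/2}.
\end{equation}
Fix a radial mollifier $\eta_R$ supported in $B(0,R)$, with $R<1$, and define
\[
\hh^\lambda_R=-\Delta_y+\frac gM\sum_i\eta_R(y-x_i)+\frac{\lambda g_B}N\sum_{k\ge2}\eta_R(y-y_k),\qquad\|\Psi\|_*^2=\|\Psi\|^2+\|\nabla_y\Psi\|^2+\|\V^{1/2}\Psi\|^2 .
\]

\begin{lemma}\label{l:hom}
Fix $\alpha\in C_c^\infty$, $R$ and $E'$. For $\Phi\in\Ran P'_{E'}$ put
\begin{align*}
r_1&=H(1-S)\alpha\Phi-(1-S)\alpha H'\Phi-\hh_R^1\alpha\Phi,\\
r_2&=(-\Delta_y+\V_F+\tfrac12\V_B)(1-S)\alpha\Phi-\hh_R^{1/2}\alpha\Phi .
\end{align*}
Then, for all $\Psi\in L^2(\R^3;\mathscr H')$ and $l=1,2$,
\[
|\la\Psi,r_l\ra|\le\big(CR^{1/10}+o(1)\big)\|\Phi\|_{\K'}\|\Psi\|_*,\qquad\|(1-S)\alpha\Phi\|_*\le(C+o(1))\|\Phi\|,
\]
where $C$ does not depend on $R$ or $E'$.
\end{lemma}

\begin{proof}
By \eqref{scat}, the first two terms of $r_1$ add up to
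\begin{multline*}
\Big(-\Delta_y+\sum_zU_z\Big)\alpha\Phi-\sum_z\V_z(S-w_z)\alpha\Phi\\
+(S\Delta\alpha+2\nabla S\cdot\nabla\alpha)\Phi+2\alpha\Big(\e\sum_i\nabla_{x_i}S\cdot\nabla_{x_i}\Phi+\sum_{k\ge2}\nabla_{y_k}S\cdot\nabla_{y_k}\Phi\Big).
\end{multline*}
We have $\|\nabla w_z\|_{6/5}\les m_z\e^{1/2}$. Together with \eqref{Ssmall} and the Sobolev inequality in $y$, this shows that the second line contributes $O(\e^{1/2})\|\Phi\|_{\K'}\|\Psi\|_*$.

Put $Q=\sum_{z\ne z'}m_zm_{z'}F_0(z-z')$. By \eqref{pairs}, $\la\Phi,Q\Phi\ra=o(1)\|\Phi\|^2$. Jensen's inequality gives
\[
(S-w_z)^2\les\sum_{z'\ne z}m_{z'}|y-z'|^{-2}\1(|y-z'|\le\e).
\]
Since $\V_z\les m_z^{-2}\1(|y-z|\les m_z)$, it follows that $\sum_z\int\V_z(S-w_z)^2dy\les Q$. By Cauchy--Schwarz, the term with $S-w_z$ contributes $o(1)\|\Phi\|\|\V^{1/2}\Psi\|$. Similarly $\|\nabla S\|_2^2+\int\V(1-S)^2dy\les1+Q$, which proves the bound on $\|(1-S)\alpha\Phi\|_*$.

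It remains to compare $\sum_zU_z$ with the potential in $\hh^1_R$. By Newton's theorem,
\[
\e^{-3}u_*(\cdot/\e)-\eta_R=\dv\mathbf E,\qquad|\mathbf E(x)|\les(|x|+\e)^{-2}\1(|x|\le R).
\]
For the scatterers of either species,
\[
\Big\|\sum_zm_z\mathbf E(\cdot-z)\Big\|_2^2\les\frac1{M\e}+\sum_{z\ne z'}m_zm_{z'}\frac{\1(|z-z'|\le2R)}{|z-z'|}.
\]
For bosons the last sum is $\les R\,\K'$ by Hardy's inequality. For fermions we fix one particle and apply the Lieb--Thirring inequality \cite{LT} to the others. Since $\int_{|x|\le2R}|x|^{-5/2}dx\les R^{1/2}$, the sum is $\les\sigma^{-1}\K'+\sigma^{3/2}R^{1/2}$ for all $\sigma>0$. The choice $\sigma=R^{-1/5}$ gives $R^{1/5}\K'$. One integration by parts in $y$ proves the claim for $r_1$.

For $r_2$, the equations \eqref{scat} give
\[
(-\Delta_y+\V_z)(1-w_z)=\frac{U_z+\e\V_z(1-w_z)}{1+\e}\quad\text{or}\quad(-\Delta_y+\tfrac12\V_z)(1-w_z)=\tfrac12U_z,
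\]
for a fermion or a boson respectively. The terms $\e\V_z$ contribute $O(\e)$. The rest is estimated as before.
\end{proof}

On the support of $\alpha$, the function $\eta_R(y-x)$ is a uniform limit of finite sums of products of test functions. Hence the compression of $b'\hh_R^\lambda b$ belongs to $\A$, for $b$ as in \eqref{gen} and $b'$ either of that form or the identity. Its value at $\omega$ is
\begin{equation}\label{hvalue}
\Tr\Big(\gamma_\omega\,b'\big(-\Delta+\eta_R*(g\rho_\omega+\lambda g_Bn_\omega)\big)b\Big).
\end{equation}

\begin{proposition}[Energy lower bound]\label{p:en}
If $e(\omega)<\infty$, then $\mathcal E(f_\omega,\gamma_\omega)\le e(\omega)$.
\end{proposition}

\begin{proof}
Take $\psi$ as in \eqref{eig}, and let $\mathfrak q\ge0$ be the quadratic form of $-\Delta_y+\V_F+\frac12\V_B$. By \eqref{Knorm},
\[
e(\omega)\ge\int|v|^2f_\omega+\liminf\mathfrak q(\psi,\psi).
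\]
Let $p$ be a finite sum of operators $|\alpha\ra\la\alpha'|$ acting on $y$, and put $\Xi=(1-S)P'_{E'}p\psi$. Then $\mathfrak q(\psi,\psi)\ge2\re\mathfrak q(\psi,\Xi)-\mathfrak q(\Xi,\Xi)$. We apply Lemma \ref{l:hom} with $\Psi=\psi$ and with $\Psi=\Xi$, and then remove $S$ and $P'_{E'}$. This gives
\[
\mathfrak q(\psi,\psi)\ge2\re\la\psi,\hh_R^{1/2}p\psi\ra-\la p\psi,\hh_R^{1/2}p\psi\ra-C_pR^{1/10}-C_{p,R}E'^{-1/2}-o(1).
\]
By \eqref{eig} and \eqref{hvalue} we may let $\e\to0$, then $E'\to\infty$, and then $R\to0$. With $\hh=-\Delta+g\rho_\omega+\frac12g_Bn_\omega$, the right side becomes $2\re\Tr(\gamma_\omega\hh p)-\Tr(\gamma_\omega p^*\hh p)$. Finally let $p$ run through $H^1$-orthogonal projections that increase to the identity. Since $\rho_\omega,n_\omega\in L^{5/3}$, the form of $\hh$ is continuous on $H^1$, and the limit is $\Tr(\gamma_\omega\hh)$.
\end{proof}

\begin{proposition}\label{p:B}
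For $b=|\alpha\ra\la\alpha|$, the observable $A_B(b)$ has the derivative
\[
\Tr\big(\gamma_\omega\,i[-\Delta+g\rho_\omega+g_Bn_\omega,b]\big).
\]
\end{proposition}

\begin{proof}
Put $\beta\psi=\int\bar\alpha(1-S)\psi\,dy\in\mathscr H'$ and $\tilde A=P\beta^*P'_{E'}\beta P$. By \eqref{Ssmall}, $\|\tilde A-PA_B(b)P\|\les E'^{-1/2}+o(1)$. Let $\psi\in\Ran P$ be a unit vector and $\Phi=P'_{E'}\beta\psi$. Again by \eqref{Ssmall}, $\|\Phi\|_{\K'}\le C+o(1)$ with $C$ independent of $E'$. The number $\la\psi,\beta^*H'\Phi\ra$ is real, so Lemma \ref{l:hom} gives
\begin{align*}
\la\psi,i[H,\tilde A]\psi\ra&=-2\im\la\psi,(H\beta^*-\beta^*H')\Phi\ra\\
&=\la\psi,i[\hh^1_R,b]\psi\ra+O(R^{1/10})+O_R(E'^{-1/2})+o(1).
\end{align*}
Choose $R=1/m$, then $E'$ large, and let $D_m$ be the compression of $i[\hh_R^1,b]$. By \eqref{hvalue}, $D_m(\omega)$ converges boundedly to the stated limit.
\end{proof}

\section{The Fermions}\label{s:fer}

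We now let one-fermion operators depend on the boson positions $Y$. Let $c(\phi)$ be the fermionic annihilation operator, so that $\dG(|\phi\ra\la\phi'|)=c(\phi)^*c(\phi')$. For each fixed $Y$ and each function $F\ge0$,
\begin{equation}\label{car}
\|\dG(T)\|\le\|T\|_{\rm tr},\qquad\|c(\phi)\Phi\|\le\|\phi F^{-1/2}\|_2\,\|\dG(F)^{1/2}\Phi\| .
\end{equation}
The first bound is the Pauli principle, and the second is the Cauchy--Schwarz inequality. Define the Jastrow factor and the dressed and bare densities by
\[
J(x)=\prod_j\big(1-w(x-y_j)\big),\qquad\T_z=\dG(JT_zJ),\qquad\T_z^0=\dG(T_z).
\]
For each $Y$, \eqref{car} gives
\begin{equation}\label{undress}
\int\|\T_z-\T^0_z\|^2dz\les\int(1-J)^2dx\le N\|w\|_1\les\e .
\end{equation}

The bare density does not increase the energy:
\begin{equation}\label{Tenergy}
\|\T_z^0\Phi\|_\K\les\|\Phi\|_\K .
\end{equation}
Indeed, $\T^0_z$ commutes with the purely bosonic part of $H$. The rest of $H/N$ is $\dG(k_Y)$ with $k_Y=N^{-1}(-\e\Delta+\sum_jV_M(\cdot-y_j))$, and $\la h_z,k_Yh_z\ra\les1$. By the anticommutation relations,
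\[
\|\dG(k_Y)^{1/2}\T_z^0\Phi\|\les\|\dG(k_Y)^{1/2}\Phi\|+\|k_Y^{1/2}h_z\|_2\|\Phi\| .
\]

\subsection{The commutator with the Hamiltonian}
Let $J'$ be the product $J$ without the factor $j=1$. Put $\xi=(x-y_1)/\e$ and $\xi'=(x'-y_1)/\e$, and define
\[
\bar u(\xi,\xi')=\int_0^1u_*\big(t\xi+(1-t)\xi'\big)dt,\qquad\mathbf d^\delta=\big(1-\chi(\cdot/\delta)\big)\nabla\big(\chi/|\cdot|\big).
\]
Let $\mathbf S_z$ be the operator with kernel $g_\e(\xi-\xi')\bar u(\xi,\xi')T_z(x,x')$. Let $\mathbf G^\delta$ be multiplication by $a_{1+\e}\mathbf d^\delta(\xi)$. We write $\nabla_1=\nabla_{y_1}$.

\begin{lemma}\label{l:comm}
Fix $E$, $h$ and $h'$. There are Hilbert seminorms $L_z$ on $\Ran P_E$ with $\int L_z(\Phi)^2dz\les\|\Phi\|^2$ and the following property. For $0<\delta\le1/2$, small $\e$, and $\Phi,\Phi'\in\Ran P_E$,
\begin{multline}\label{comm}
\la\Phi,[H,\T_z]\Phi'\ra=\dv_z\la\Phi,\dG(J\mathbf T_zJ)\Phi'\ra+\e^{-3}\big\la\Phi,\dG\big(J'(\mathbf S_z-2\mathbf G^\delta T_z)J'\big)\cdot\nabla_1\Phi'\big\ra\\
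+\e^{-3}\big\la\nabla_1\Phi,\dG\big(J'(\mathbf S_z+2T_z\mathbf G^\delta)J'\big)\Phi'\big\ra+R_z .
\end{multline}
The second and third terms are bounded by $C_\delta L_z(\Phi)L_z(\Phi')$, and
\[
|R_z|\le\big(C\delta^{3/8}+C_\delta\e^{1/12}\big)L_z(\Phi)L_z(\Phi').
\]
\end{lemma}

\begin{proof}
\emph{Step 1. The algebra.} Consider the operator $JT_zJ$ acting on a fermion $x$. The part of $H$ that does not commute with it is $H_0+\sum_jV_M(x-y_j)$, where $H_0=-\e\Delta_x-\sum_j\Delta_{y_j}$. An index $j$ on a function means evaluation at $x-y_j$, and a superscript on $J$ means that those factors are omitted. By \eqref{scat},
\[
\Big(H_0+\sum_j(V_M)_j\Big)J=JH_0+\sum_jJ^{(j)}\Big(U_j+2\e(\nabla w)_j\cdot\nabla_x-2(\nabla w)_j\cdot\nabla_{y_j}\Big)-\e Z,
\]
where $Z=\sum_{j\ne k}(\nabla w)_j\cdot(\nabla w)_kJ^{(jk)}$. We use this identity, its adjoint, \eqref{transport} and the symmetry of the bosons. It follows that
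\[
\la\Phi,[H,\T_z]\Phi'\ra=\dv_z\la\Phi,\dG(J\mathbf T_zJ)\Phi'\ra+\mathcal A_{T_z}(\Phi,\Phi')-\overline{\mathcal A_{T_z^*}(\Phi',\Phi)} .
\]
Here, with $\mathbf G=\e^{-1}(\nabla w)_1$ and $T_z^\nabla=|(\nabla h)_z\ra\la h'_z|$,
\begin{multline}\label{A}
\mathcal A_{T_z}(\Phi,\Phi')=\e^{-3}\Big\la\Phi,\dG\Big(J'\big[\e^{-1}U_1T_z+2\mathbf G\cdot T_z^\nabla-2\mathbf GT_z\cdot\nabla_1\big](1-w_1)J'\Big)\Phi'\Big\ra\\
-\e\la\Phi,\dG(ZT_zJ)\Phi'\ra .
\end{multline}
The gradient $\nabla_1$ acts on everything to its right. In this proof $w_1$ means $w(x-y_1)$.

\emph{Step 2. The seminorms.} Let $F=\kappa^{7/4}$ and $\mathsf B=\e\sum_jF_j$. Since $\|F\|_{3/2}\les\e^2$, the bound \eqref{ap} gives $\la\Phi,\dG(F_1)\Phi\ra\les\|\Phi\|^2$. For a large constant $C_0$ put
\[
\chi_z=\1(|y_1-z|\le C_0\e),\qquad\1_z=\1(|x-z|\le C_0\e),\qquad\Lambda_z(Y)=\big\|\e Z\mathsf B^{-1/2}(|h_z|+|h'_z|)\big\|_2 .
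\]
We define
\begin{multline*}
L_z(\Phi)^2=\e^{-3}\Big(\|\chi_z\Phi\|^2+\|\chi_z\nabla_1\Phi\|^2+\|\chi_z\dG(F_1)^{1/2}\Phi\|^2\Big)\\
+\|\dG(\mathsf B\1_z)^{1/2}\Phi\|^2+\e^{-1/6}\|\Lambda_z\Phi\|^2 .
\end{multline*}
The first three terms have bounded integral in $z$. So does the fourth, whose integral is $C\e^4N\la\Phi,\dG(F_1)\Phi\ra$.

For the last term put $r_j=|x-y_j|$. Let $\sum'_k$ denote the sum over $k\ne j$ with $r_k\ge r_j$. Since $1-w\ge c$, we have $|Z|\les\sum_j|\nabla w|_j\,J\sum'_k|\nabla w|_k$. By \eqref{wb} and $J\le\exp(-\sum_kw_k)$,
\[
\Big(J\sum\nolimits'_k|\nabla w|_k\Big)^2\les J^2\Big(\sum_kw_k\Big)\sum\nolimits'_k\kappa_k^3\le\sum\nolimits'_k\kappa_k^3 .
\]
Cauchy--Schwarz in $j$ then gives $\e^2Z^2/\mathsf B\les\e^3\sum_j\sum'_k\kappa_j^{9/4}\kappa_k^3$. In each term $r_k\ge\max(r_j,|y_j-y_k|/2)$. Integrating in $x$, we find
\[
\int\Lambda_z^2\,dz\les\e^{3+21/4}\sum_{j\ne k}\tilde F(y_j-y_k),\qquad\tilde F(x)=(|x|+\e^3)^{-9/4}\1(|x|\le2\e).
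\]
We have $\|\tilde F\|_{3/2}\les\e^{-3/4}$ and $N^2=\e^{-8}$. By \eqref{ap},
\[
\int\|\Lambda_z\Phi\|^2dz\les\e^{1/4-3/4+2/3}\|\Phi\|^2=\e^{1/6}\|\Phi\|^2 .
\]
This proves the bound on $\int L_z^2\,dz$. By \eqref{car}, the last term in \eqref{A} is
\[
\les\|\dG(\mathsf B\1_z)^{1/2}\Phi\|\,\|\Lambda_z\Phi'\|\le\e^{1/12}L_z(\Phi)L_z(\Phi').
\]

\emph{Step 3. The two-body terms.} The first term in \eqref{A} vanishes unless $\chi_z=1$. The factor $J'$ is bounded by one and does not depend on $y_1$. In this step, sizes are measured in units of $L_z(\Phi)L_z(\Phi')$.

We have $|\mathbf G|\les\kappa_1^2$ and $\e^{-3}\int_{|x|\le\delta\e}\kappa^{9/4}dx\les\delta^{3/4}$. So \eqref{car} gives, for each $Y$,
\begin{equation}\label{core}
\begin{aligned}
\|c(J'\mathbf Gh_z)\Phi\|&\les\|\dG(F_1)^{1/2}\Phi\|,\\
\|c(J'(\mathbf G-\mathbf G^\delta)h_z)\Phi\|&\les\delta^{3/8}\|\dG(F_1)^{1/2}\Phi\| .
\end{aligned}
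\end{equation}
The same holds with $h'$ or $\nabla h$ in place of $h$.

We first remove the factor $1-w_1$ from \eqref{A}. Since $\|w_1h'_z\|_2\les\e^2$, replacing it by $1$ where it is not differentiated costs $O(\e)$. Its gradient is $\e\mathbf G$, which costs $O(\e)$ by \eqref{core}. Next we replace $\mathbf G$ by $\mathbf G^\delta$, at the cost $O(\delta^{3/8})$.

The field $\mathbf d^\delta$ is radial, so $\mathbf d^\delta=\nabla m$ for some $m\in C_c^\infty$. Hence $\mathbf G^\delta=-\e a_{1+\e}\nabla_1[m(\xi)]$. After an integration by parts in $y_1$, the term with $T_z^\nabla$ is $O_\delta(\e)$.

The two terms with $U_1$ combine into $\e^{-1}[U_1,T_z]$. This is where the factor $1/\e$ cancels. We have
\[
u_*(\xi)-u_*(\xi')=-\e\dv_{y_1}\big[(\xi-\xi')\bar u(\xi,\xi')\big],\qquad\text{so}\qquad\e^{-1}[U_1,T_z]=-\dv_{y_1}\mathbf S_z .
\]
Another integration by parts yields \eqref{comm}. In the variables $(x-z)/\e$ and $(x'-z)/\e$, the kernels of $\mathbf S_z$, $\mathbf G^\delta T_z$ and $T_z\mathbf G^\delta$ are uniformly smooth and compactly supported. Their trace norms are therefore $O_\delta(1)$, which bounds the two main terms.
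\end{proof}

For the primed system the same proof applies, with an irrelevant factor $1-1/N$ in the main terms.

\subsection{A normal form}
Let $\Pi_K=\chi(-i\nabla_y/K)$ and let $\partial$ be a component of $\nabla_y$. On $L^2(\R^3;\mathscr H')$ consider
\[
X=\zeta(y)\,\T'_y\,\partial,\qquad X_{K,K'}=\Pi_K\,\zeta(y)\,\T^0_y\,\partial\,\Pi_{K'},
\]
where $\T'_y=\dG(J'T_yJ')$ is the dressed density of the primed system.

\begin{lemma}\label{l:nf}
Fix $P=P_E$. For $K,K'\ge1$ there are operators $\mathcal C$ with $\|\mathcal C\|\les1/K'$ such that
\[
\limsup_{K'\to\infty}\,\limsup_{\e\to0}\big\|P\big(X+[H,\mathcal C]-X_{K,K'}\big)P\big\|\les1/K .
\]
\end{lemma}

\begin{proof}
Put $P'=P'_{K^2}$ and
\[
\mathcal C=\Pi_K\,\zeta(y)\,P'\T'_yP'\,G,\qquad G=\partial(1-\Pi_{K'})(-\Delta_y)^{-1}.
\]
Let $\psi,\psi'\in\Ran P$ be unit vectors. All Sobolev norms refer to $y$.

\emph{Step 1. Inserting the cutoffs.} In $\la\psi,X\psi'\ra$ we replace $\psi$ by $\Pi_K\psi$, at the cost $O(1/K)$. By \eqref{undress} and the Sobolev inequality in $y$, applied for each $y_2,\dots,y_N$,
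\[
\|(\T'_y-\T_y^0)^*\Pi_K\psi\|\les\e^{1/2}\|\Pi_K\psi\|_{H^2}=o(1).
\]
Hence the part $\Pi_{K'}\psi'$ of $\psi'$ contributes $\la\psi,X_{K,K'}\psi'\ra+o(1)$. By the same bound and \eqref{Tenergy},
\[
\|(1-P')\Pi_K\psi\|+\|(1-P')\T_y'^*\Pi_K\psi\|\les1/K+o(1).
\]
So the part $(1-\Pi_{K'})\psi'$ contributes $\la\psi,\mathcal C(-\Delta_y)\psi'\ra+O(1/K)+o(1)$. Now
\[
\mathcal C(-\Delta_y)+[H,\mathcal C]=-\Delta_y\mathcal C+[H',\mathcal C]+\V\mathcal C-\mathcal C\V .
\]
We show that the four terms on the right vanish as $\e\to0$ and then $K'\to\infty$. From now on constants may depend on $K$.

We have $\|\mathcal C\psi'\|_{H^2}\les1/K'$. Since $\int\V\,dy\les1$, also $\|\V^{1/2}\mathcal C\psi'\|\les1/K'$. This settles the first and third terms.

\emph{Step 2. The term $[H',\mathcal C]$.} Put $\phi=P'\Pi_K\psi$ and $\phi'=P'G\psi'$. These functions of $y$ take values in $\Ran P'$, and
\[
\|\phi\|_{H^{7/4}}\les1,\qquad\|\phi'\|_{H^{7/4}}\les K'^{-1/4},\qquad\la\psi,[H',\mathcal C]\psi'\ra=\int\zeta(y)\la\phi(y),[H',\T'_y]\phi'(y)\ra\,dy .
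\]
Apply Lemma \ref{l:comm} to the primed system, with $\delta=1/2$. After an integration by parts, the divergence term is $\les\|\phi\|_{H^1}\|\phi'\|_{H^1}$. The other terms are $\les\int L_y(\phi(y))L_y(\phi'(y))\,dy$. The Sobolev inequality for functions with values in a Hilbert space gives
\[
\int L_z(\phi(z))^2dz\le\int\sup_yL_z(\phi(y))^2dz\les\iint L_z\big((1-\Delta)^{7/8}\phi(y)\big)^2dy\,dz\les\|\phi\|_{H^{7/4}}^2,
\]
and likewise for $\phi'$. So this term is $O(K'^{-1/4})$.

\emph{Step 3. The term $\mathcal C\V$.} It is $\les\|\V^{1/2}\Xi\|$, where $\Xi=\mathcal C^*\psi$ takes values in $\Ran P'$. The operator $G^*$ gains one derivative, and $\|\nabla_y\T'_y\|\les1/\e$. Hence
\[
\|\Xi\|_{H^{9/10}}\les K'^{-1/10},\qquad\|\Xi\|_{H^2}\les1/\e .
\]
On the ball $B_i=B(x_i,\e)$ we have $\sup_{B_i}|\Xi|^2\les\e^{-3}\int_{B_i}(|\Xi|^2+\e^4|\nabla^2\Xi|^2)$. Also $\int V_M\les\e^3$ and $\|\rho^\e\|_\infty\les\e^{-9/5}\Theta$. With the embedding $H^{9/10}\subset L^5$, we get for each configuration
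\[
\int\V_F|\Xi|^2dy\les\int\rho^\e\big(|\Xi|^2+\e^4|\nabla^2\Xi|^2\big)dy\les\Theta\Big(\|\Xi\|^2_{H^{9/10}}+\e^{11/5}\|\Xi\|_{H^2}^2\Big).
\]
The form of $\Theta$ is bounded on $\Ran P'$ by \eqref{ap}. So $\|\V_F^{1/2}\Xi\|^2\les K'^{-1/5}+\e^{1/5}$.

For $\V_B$, note that $\int NW_N\les1$. Since $9/5+2>3$,
\[
\sup_p\int(1+|k|)^{-9/5}(1+|p-k|)^{-2}dk<\infty .
\]
Cauchy--Schwarz in Fourier space thus bounds the restriction of $\Xi$ to each set $\{y-y_2=\mathrm{const}\}$. We obtain
\[
\|\V_B^{1/2}\Xi\|\les\big\|(1-\Delta_y)^{9/20}(1-\Delta_{y_2})^{1/2}\Xi\big\|\les\|\Xi\|_{H^{9/10}}\les K'^{-1/10},
\]
where we used again that $\Xi$ takes values in $\Ran P'$.
\end{proof}

\subsection{The Vlasov equation}

\begin{proposition}\label{p:F}
Let $\zeta$ be real and $a(x,v)=\zeta(x)|\hat h(v)|^2$. Then $A_F(\zeta,h,h)$ has the derivative
\[
\int f_\omega\big(2v\cdot\nabla_xa-g\nabla n_\omega\cdot\nabla_va\big)\,dx\,dv .
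\]
\end{proposition}

\begin{proof}
Put $A_1=\int\zeta(z)\T_z\,dz$. By \eqref{undress}, $\|A_1-A_F\|\les\e^{1/2}$. We integrate \eqref{comm} against $i\zeta(z)$, with $\Phi=\Phi'=\psi$ a unit vector in $\Ran P$.

By \eqref{undress}, the first term gives $D^{\rm tr}=-i\int\nabla\zeta\cdot\dG(\mathbf T_z)\,dz$ up to $o(1)$. This operator belongs to $\A$, and $D^{\rm tr}(\omega)=\int f_\omega\,2v\cdot\nabla_xa$ by \eqref{values}.

The next two terms are complex conjugates of each other, because $\mathbf S_z^*=-\mathbf S_z$. Put $k(s)=\int h(s+\eta)\overline{h(\eta)}\,d\eta$, so that $\hat k=|\hat h|^2$. For $\xi$ and $\xi'$ in a bounded set,
\[
\int\zeta(z)T_z(x,x')\,dz=\zeta(y_1)\,k(\xi-\xi')+O(\e),
\]
together with all derivatives in $\xi$ and $\xi'$. Therefore
\begin{equation}\label{force}
\la\psi,i[H,A_1]\psi\ra=\la\psi,D^{\rm tr}\psi\ra+2\re\big\la\psi,\zeta(y)\,\dG(J'\theta_yJ')\cdot\nabla_y\psi\big\ra+O(\delta^{3/8})+o(1).
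\end{equation}
Here $\theta_y$ is the operator with kernel $\e^{-3}\theta(\xi,\xi')$, and
\[
\theta(\xi,\xi')=i\Big(g(\xi-\xi')\bar u(\xi,\xi')-2\mathfrak a\,\mathbf d^\delta(\xi)\Big)k(\xi-\xi')\in C_c^\infty(\R^6;\mathbb C^3).
\]
To a kernel $\theta$ we associate the symbol $\sigma_\theta(v)=\iint\theta(\xi,\xi')e^{-iv\cdot(\xi-\xi')}d\xi\,d\xi'$. For $\theta=|h\ra\la h'|$ this is $\hat h\overline{\hat h'}$, and so $\|\sigma_\theta\|_1\le(2\pi)^3\|\theta\|_{\rm tr}$ in general. Since $\int u_*=1$ and $\int\mathbf d^\delta=0$, our kernel has the symbol
\[
\sigma_\theta(v)=ig\int s\,k(s)e^{-iv\cdot s}ds=-g\nabla_v|\hat h|^2 ,
\]
which does not depend on $\delta$.

Given $m$, take $\delta=1/m$. Choose a finite sum $\theta^m$ of rank one kernels with factors in $C_c^\infty$ such that $\|\theta^m-\theta\|_{\rm tr}\le1/m$. Replacing $\theta$ by $\theta^m$ in \eqref{force} costs $O(1/m)$. The force term then becomes $2\re\la\psi,X\psi\ra$, where $X$ is a finite sum of operators of the type in Lemma \ref{l:nf}. Let $\mathcal C$ and $X_{K,K'}$ be the corresponding sums. Choose $K\geq m$ large, and then $K'\geq m$ large, so that $\|\mathcal C\|$ and the error in that lemma are at most $1/m$. Then
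\[
\tilde A_m=P\big(A_1-i(\mathcal C-\mathcal C^*)\big)P,\qquad D_m=D^{\rm tr}+X_{K,K'}+X_{K,K'}^*
\]
satisfy the norm estimates in Definition \ref{d:der}.

It remains to identify $D_m$. Each summand of $X_{K,K'}$ has the form $\int\zeta(y)\T_y^0A_B(b_y)\,dy$, where $b_y$ has rank one and is norm continuous in $y$. A partition of unity shows that it is a norm limit, uniformly in $\e$, of finite sums of products $A_FA_B$. So $D_m\in\A$, and by \eqref{values}
\[
X_{K,K'}(\omega)=\int\zeta(y)\Big(\int\sigma_{\theta^m}(v)f_\omega(y,v)\,dv\Big)\cdot(\nabla\Pi_{K'}\gamma_\omega\Pi_K)(y,y)\,dy .
\]
As $m\to\infty$, the inner integral converges uniformly to $-g\int\nabla_v|\hat h|^2f_\omega\,dv$. The function $(\nabla\Pi_{K'}\gamma_\omega\Pi_K)(y,y)$ converges in $L^1$ to $(\nabla\gamma_\omega)(y,y)$, with norm $\les e(\omega)^{1/2}$. Since $2\re(\nabla\gamma_\omega)(y,y)=\nabla n_\omega(y)$, the claim follows.
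\end{proof}

\section{Passage to the Limit: Proof of Theorem \ref{thm1}}\label{s:lim}

We use two published results.
\begin{itemize}
\item \emph{The superposition principle} \cite[Theorem 7.1]{AT}. Let $(\mu_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Suppose it solves the continuity equation, tested against smooth cylindrical functions, for a Borel vector field whose components are integrable. Then there is a probability measure on $C([0,T];\R^{\mathbb N})$ with marginals $\mu_t$ that is concentrated on integral curves of the field.
\item \emph{Yajima's theorem} \cite{Yajima}. Let $\U\in L^\infty([0,T];L^{5/3}(\R^3))$ be real. For every $u_0\in L^2$, the equation $i\partial_tu=(-\Delta+\U)u$ has a solution in $C([0,T];L^2)\cap L^{20/9}([0,T];L^5)$ with constant $L^2$ norm.
\end{itemize}

\emph{Step 1. Concentration of the energy.} Any limit point of the states $A\mapsto\la\psi_0,A\psi_0\ra$ is a probability measure $\mu_0$ on $\Omega$. Lemma \ref{l:data}(ii), applied to the observables $\min(H/N,L)$ with $L\to\infty$, gives $\int e\,d\mu_0\le E_0$. By Lemma \ref{l:data}(i), $(f_\omega,\gamma_\omega)=(f_0,|\vp_0\ra\la\vp_0|)$ for $\mu_0$-almost every $\omega$. By Proposition \ref{p:en}, $e\ge E_0$ almost everywhere. Hence $e=E_0$ almost everywhere.

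The spectral distribution of $H$ is conserved. So $\|(\K^{-1}-(1+E_0)^{-1})\psi_t\|\to0$ uniformly in $t$. Put $\Omega_0=\{e=E_0\}$ and $P=P_{E_0+1}$. Since $\A$ is commutative, every $B\in\A$ satisfies
\begin{equation}\label{shell}
\limsup_{\e\to0}\sup_t\|B\psi_t\|\le\max_{\Omega_0}|B|,\qquad\lim_{\e\to0}\sup_t\|(1-P)B\psi_t\|=0 .
\end{equation}

\emph{Step 2. The Liouville equation.} Choose a countable family $(A_l)$ of observables as in Propositions \ref{p:B} and \ref{p:F}. We require that the vectors $\alpha$ are dense in $H^1$, and that the symbols $a$ span a dense subspace of the real Schwartz space. This is possible by polarization. Let $d_l$ be their derivatives. By \eqref{values}, the $A_l$ embed $\Omega_0$ as a compact subset of $\R^{\mathbb N}$.

Take finitely many of them, say $A_1,\dots,A_k$, with repetitions allowed. Let $\tilde A_{l,m}$ and $D_{l,m}$ be as in Definition \ref{d:der}. The bounded convergence in that definition shows that $\limsup_\e\|PD_{l,m}P\|$ is bounded in $m$. We differentiate $\la P\psi_t,\tilde A_{1,m}\cdots\tilde A_{k,m}P\psi_t\ra$ by the Leibniz rule, and then remove the projections with \eqref{shell}. Writing $\la\cdot\ra_t$ for the expectation in $\psi_t$, we find
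\begin{equation}\label{leib}
\Big\la\prod_lA_l\Big\ra_t-\Big\la\prod_lA_l\Big\ra_{t'}=\int_{t'}^t\sum_l\Big\la D_{l,m}\prod_{l'\ne l}A_{l'}\Big\ra_s\,ds+r_{m,\e}(t,t'),
\end{equation}
where $\lim_m\limsup_\e\sup_{t,t'\in[0,T]}|r_{m,\e}|=0$.

In particular, expectations of polynomials in the $A_l$ are asymptotically equicontinuous in $t$. By \eqref{shell} and the Stone--Weierstrass theorem on $\Omega_0$, the same holds for all elements of $\A$. Along a subsequence we thus have
\[
\la B\ra_t\to\int B\,d\mu_t\qquad\text{uniformly on }[0,T],\text{ for all }B\in\A,
\]
with a weakly continuous family of probability measures $\mu_t$ on $\Omega_0$. Let $\e\to0$ and then $m\to\infty$ in \eqref{leib}. Polynomials are dense in $C^1$ on cubes, so $\mu_t$ solves the continuity equation for the field $(d_l)$.

\emph{Step 3. The paths are weak solutions.} The superposition principle gives a measure $\mathbb P$ on continuous paths $(f_t,\gamma_t)$ in $\Omega_0$, starting at $(f_0,|\vp_0\ra\la\vp_0|)$. By Proposition \ref{p:en}, $\mathcal E(f_t,\gamma_t)\le E_0$ for all $t$. By density of the test functions, almost every path solves the Vlasov equation with force $-g\nabla n$, and satisfies
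\[
\frac d{dt}\la\alpha,\gamma_t\alpha\ra=-2\im\la\gamma_t\alpha,(-\Delta+\U)\alpha\ra\quad\text{for all }\alpha\in H^1,\qquad\U=g\rho+g_Bn\in L^\infty_tL^{5/3}_x .
\]
Let $u$ be the solution from Yajima's theorem with $u_0=\vp_0$. Then
\[
\frac d{dt}\la\Pi_Ku,\gamma\,\Pi_Ku\ra=2\im\la\gamma\,\Pi_Ku,\Pi_K\U u-\U\Pi_Ku\ra .
\]
The operators $\gamma_t$ map $L^2$ into $H^1\subset L^5$ uniformly, and $\Pi_K\U u-\U\Pi_Ku\to0$ in $L^1_tL^{5/4}_x$ as $K\to\infty$. Hence $\la u_t,\gamma_tu_t\ra=1$ for all $t$. Since $\gamma_t\geq0$ and $\Tr\gamma_t\le1$, we get $\gamma_t=|u_t\ra\la u_t|$. So $(f,u)$ is a weak solution.

The convergence of the $\la A_l\ra_t$ gives the weak convergence of $f^\e_t$ and of $\gamma_B(t)/N$ to the stated limits. The operators $\gamma_B(t)/N$ are nonnegative and their limit has trace one, so they converge in trace norm. \qed

\section{Weak--Strong Uniqueness: Proof of Theorem \ref{thm2}}\label{s:ws}

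It suffices to prove uniqueness. Indeed, the measure in Theorem \ref{thm1} is then a Dirac mass for every subsequence. If $f_0$ takes only the values $0$ and $(2\pi)^{-3}$, then $\|f_t\|_2^2=(2\pi)^{-3}\ge\|f_t^\e\|_2^2$, so weak convergence implies strong convergence.

Let $(f,\vp)$ be the regular solution and $(f',u)$ a weak solution with the same data. In this section primes refer to the weak solution, and constants depend on $(f,\vp)$ and $T$. Put $n=|\vp|^2$, $n'=|u|^2$ and $\U=g\rho+g_Bn$. Write $\delta f=f'-f$ and $\delta u=u-\vp$, and similarly $\delta\rho$, $\delta n$, $\delta\U$. Then
\begin{equation}\label{du}
i\partial_t\delta u=(-\Delta+\U)\delta u+\delta\U\,u\quad\text{in }L^\infty_tH^{-1},\qquad\delta n=2\re(\bar\vp\,\delta u)+|\delta u|^2 .
\end{equation}
Define the bounded functions
\[
X(t)=\|\delta u\|_{H^1}^2+\int\rho'|\delta u|^2,\qquad Y(t)=\int_0^tX .
\]
We will prove $X\les Y$.

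Let $\mathcal L=\partial_t+2v\cdot\nabla_x-g\nabla n\cdot\nabla_v$. Let $a(t,x,v)$ be of class $C^1$, bounded with its derivatives, and compactly supported in $v$. Then
\begin{equation}\label{df}
\frac d{dt}\int a\,\delta f=\int(\mathcal La)\,\delta f-g\int f'\,\nabla_va\cdot\nabla\delta n .
\end{equation}

\emph{Step 1. Fast fermions.} Let $\lambda$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $a=\lambda(|v|-R_0-R_1t)$, where $R_0\geq1$ bounds the velocities in the support of $f_0$ and $R_1=1+g\|\nabla n\|_\infty$. Then $a=1$ on the support of $f$, and $\mathcal La\ge|\nabla_va|$. Since
\[
g|\nabla\delta n|\le1+g^2|\nabla(\bar\vp\,\delta u)|^2+g\big|\nabla|\delta u|^2\big|,
\]
the identity \eqref{df} gives $\frac d{dt}\int a\,\delta f\ge-CX$. As $\int f'\le\int f$, we obtain, with $R=R_0+R_1T+1$,
\begin{equation}\label{tail}
\int_{|v|\ge R}f'\le-\int a\,\delta f\les Y .
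\end{equation}

\emph{Step 2. Moments.} For $b\in C_c^\infty(\R^3_v)$ put $m_b=\int b\,\delta f\,dv$. This function is bounded in $L^1\cap L^\infty$. Use \eqref{df} with the solution of $\mathcal La=0$ that equals $\zeta(x)b(v)$ at time $t$. The flow is bi-Lipschitz and preserves volume, and $\|\nabla|\delta u|^2\|_{3/2}\les X$. Hence
\[
\Big|\int\zeta m_b\Big|\les Y^{1/2}\|\zeta\|_{H^1}+Y\|\zeta\|_{W^{1,3}} .
\]
We apply this to $\Pi_K\zeta$, and pair $(1-\Pi_K)\zeta$ with $m_b$ in $L^2$. This gives $\|m_b\|_{H^{-1}}\les Y^{1/2}+YK^{1/2}+K^{-1}$ for $K\ge1$. With $K=1+Y^{-1/2}$ we conclude
\begin{equation}\label{mom}
\|m_b\|_{H^{-1}}\les Y^{1/2}.
\end{equation}
By \eqref{df},
\begin{equation}\label{dmom}
\partial_tm_b=-\dv m_{2vb}-g\nabla n\cdot m_{\nabla b}-g\nabla\delta n\cdot\int f'\nabla b\,dv,\qquad\|\partial_tm_b\|_{H^{-2}}\les(X+Y)^{1/2}.
\end{equation}

Let $\chi_R=\chi(v/2R)$, and split $\delta\rho=m_{\chi_R}+\rho_{\rm t}$ with $\rho_{\rm t}=\int(1-\chi_R)f'dv$. By \eqref{tail}, $\|\rho_{\rm t}\|_1\les Y$ and $\int\rho_{\rm t}|\delta u|\les(XY)^{1/2}$. So for every $\phi$ in a bounded subset of $H^2$,
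\begin{equation}\label{pairing}
\Big|\int\delta\rho\,\bar\phi\,\delta u\Big|\les(XY)^{1/2},\qquad\Big|\int\delta\U\,\bar\phi\,\delta u\Big|\les X+Y .
\end{equation}
Since $\frac d{dt}\|\delta u\|_2^2=2\im\la\delta u,\delta\U\,\vp\ra$, it follows that $\|\delta u\|_2^2\les Y$.

\emph{Step 3. The relative energy.} Put $\mathsf e=|v|^2+gn$. Expanding the energy, we find
\begin{multline*}
0\ge\mathcal E(f',u)-\mathcal E(f,\vp)=\int\mathsf e\,\delta f+2\re\la i\partial_t\vp,\delta u\ra+\|\nabla\delta u\|_2^2+g\int\rho'|\delta u|^2\\
+2g\re\int\delta\rho\,\bar\vp\,\delta u+g_B\int\Big(n|\delta u|^2+\frac12(\delta n)^2\Big).
\end{multline*}
We drop the last integral and the term $\int(1-\chi_R)\mathsf ef'$, which are nonnegative. By Step 2,
\begin{equation}\label{coerc}
cX\le-\ell+CY,\qquad\ell(t)=\int\chi_R\,\mathsf e\,\delta f+2\re\la i\partial_t\vp,\delta u\ra .
\end{equation}

Let $\mathbf j=\int2vf\,dv$, so that $\partial_t\rho=-\dv\mathbf j$, and let $\mathbf k=\int\nabla_v(\chi_R\mathsf e)\,\delta f\,dv$. We have $\mathcal L\mathsf e=g\partial_tn$. From \eqref{df}, \eqref{tail} and \eqref{du},
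\begin{align*}
\frac d{dt}\int\chi_R\,\mathsf e\,\delta f&=g\int\partial_tn\,\delta\rho-g\int(\mathbf j+\mathbf k)\cdot\nabla\delta n+O(Y),\\
\frac d{dt}\,2\re\la i\partial_t\vp,\delta u\ra&=2\re\int\partial_t\U\,\bar\vp\,\delta u-\int\delta\U\,\big(\partial_tn+2\re(\partial_t\bar\vp\,\delta u)\big).
\end{align*}
In the sum the linear terms cancel, and
\[
\frac{d\ell}{dt}=-g\int\mathbf k\cdot\nabla\delta n-g\int\mathbf j\cdot\nabla|\delta u|^2-g_B\int\partial_tn\,|\delta u|^2-2\re\int\delta\U\,\partial_t\bar\vp\,\delta u+O(Y).
\]
The functions $\mathbf j$, $\mathbf k$ and $\partial_tn$ are bounded. By \eqref{pairing},
\begin{equation}\label{dl}
\frac{d\ell}{dt}=2g\re\la\tau,\delta u\ra+O(X+Y),\qquad\tau=\vp\dv\mathbf k .
\end{equation}
The remaining term loses a derivative, because $\mathbf k$ is small only in $H^{-1}$.

\emph{Step 4. A normal form.} Let $G=(1-\Delta)^{-1}$. Since $\mathbf k=m_{\nabla(|v|^2\chi_R)}+gn\,m_{\nabla\chi_R}$, Step 2 gives
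\[
\|G\tau\|_2\les Y^{1/2},\qquad\|G\tau\|_{L^\infty\cap H^1}\les1,\qquad\|G\partial_t\tau\|_{H^{-1}}\les(X+Y)^{1/2}.
\]
Put $\sigma=\vp\,m_{\chi_R}$. Equation \eqref{du} reads
\[
(1-\Delta)\delta u=i\partial_t\delta u-g\sigma+r-g\rho_{\rm t}u,\qquad r=(1-\U-gm_{\chi_R})\delta u-g_B\,\delta n\,u .
\]
We have $\|r\|_2\les X^{1/2}$ and $\|\rho_{\rm t}u\|_1\les X+Y$. Insert this into $\la\tau,\delta u\ra=\la G\tau,(1-\Delta)\delta u\ra$. The terms with $r$ and $\rho_{\rm t}$ are $O(X+Y)$. An integration by parts in time gives
\[
\Big|\int_0^t\la G\tau,i\partial_t\delta u\ra\Big|\le\|G\tau\|_2\|\delta u\|_2+\int_0^t\|G\partial_t\tau\|_{H^{-1}}\|\delta u\|_{H^1}\les Y .
\]

It remains to treat $\re\la\tau,G\sigma\ra$. Write $\mathbf k=m_{2v\chi_R}+\mathbf k'$. The gradient of $\chi_R$ vanishes for $|v|\le R$, so $\|\mathbf k'\|_1+\|m_{\nabla\chi_R}\|_1\les Y$ by \eqref{tail}. By \eqref{dmom},
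\[
\tau=-\partial_t\sigma+\partial_t\vp\,m_{\chi_R}+\vp\big(\dv\mathbf k'-g\nabla n\cdot m_{\nabla\chi_R}-g\nabla\delta n\cdot m_{\nabla\chi_R}\big).
\]
We have
\[
\|G\sigma\|_{H^1}\les Y^{1/2},\qquad\|G\sigma\|_{W^{1,\infty}}\les1,\qquad\|\nabla\delta n\|_{L^2+L^{3/2}}\les X^{1/2}.
\]
Therefore $\re\la\tau,G\sigma\ra=-\frac12\frac d{dt}\|\sigma\|_{H^{-1}}^2+O(X+Y)$, and its time integral is $O(Y)$ by \eqref{mom}.

Integrating \eqref{dl}, we obtain $|\ell|\les Y$. So $X\les Y$ by \eqref{coerc}, and Gr\"onwall's inequality gives $X=0$. Hence $u=\vp$, and $f'=f$ by \eqref{mom}. \qed

\appendix

\section{Well-posedness of the PDE}\label{a:pde}

\begin{proof}[Proof of Proposition \ref{p:lwp}]
We use the multiphase formulation of Vlasov equations, see \cite{BEH} for its history. In both cases
\[
f_0=\int\varrho_\theta(x)\,\delta\big(v-\mathbf v_\theta(x)\big)\,d\theta,
\]
with $\theta$ in a ball of $\R^3$. For smooth $f_0$ take $\varrho_\theta=f_0(\cdot,\theta)$ and $\mathbf v_\theta=c_\theta=\theta$. For \eqref{ball} take $|\theta|\le1$, $\varrho_\theta=(2\pi)^{-3}r^3$, $\mathbf v_\theta=\mathbf v_0+r\theta$ and $c_\theta=0$.

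Regularize \eqref{VGP} by using the potential $\U=\eta_R*(g\rho+g_B|\vp|^2)$, the force $\mathbf F=-g\nabla\eta_R*|\vp|^2$, and the initial value $\eta_R*\vp_0$. This is a Vlasov--Hartree system with a smooth kernel, and it has a global solution by the usual fixed point argument. As long as $\nabla\mathbf v_\theta$ stays bounded, $f_t$ keeps its multiphase form, with
\[
\partial_t\varrho_\theta+2\dv(\varrho_\theta\mathbf v_\theta)=0,\qquad\partial_t\mathbf v_\theta+2\mathbf v_\theta\cdot\nabla\mathbf v_\theta=\mathbf F .
\]
Put
\[
Z=1+\sup_\theta\big(\|\varrho_\theta\|_{H^2}+\|\mathbf v_\theta-c_\theta\|_{H^3}\big)+\|\vp\|_{H^2}+\|\partial_t\vp\|_2+\|\partial_t^2\vp\|_2 .
\]
Call a quantity \emph{controlled} if it is bounded by a polynomial in $Z$, uniformly in $R$.

The norms $\|\U\|_{H^2}$, $\|\partial_t\rho\|_{H^1}$ and $\|\partial_t\U\|_2$ are controlled. The identities
\[
-\Delta\partial_t\vp=i\partial_t^2\vp-\U\partial_t\vp-(\partial_t\U)\vp,\qquad-\Delta\vp=i\partial_t\vp-\U\vp
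\]
then show that $\|\partial_t\vp\|_{H^2}$ and $\|\vp\|_{H^4}$ are controlled, and hence so is $\|\mathbf F\|_{H^3}$. Since
\[
\partial_t^2\rho=4\nabla^2:\int\varrho_\theta\,\mathbf v_\theta\otimes\mathbf v_\theta\,d\theta-2\dv(\rho\mathbf F),
\]
the norm $\|\partial_t^2\U\|_2$ is controlled too. The energy estimates for the Schr\"odinger and transport equations read
\begin{gather*}
\frac d{dt}\|\partial_t^2\vp\|_2\le2\|\partial_t\U\,\partial_t\vp\|_2+\|(\partial_t^2\U)\vp\|_2,\qquad\frac d{dt}\|\varrho_\theta\|_{H^2}\les\|\mathbf v_\theta-c_\theta\|_{H^3}\|\varrho_\theta\|_{H^2},\\
\frac d{dt}\|\mathbf v_\theta-c_\theta\|_{H^3}\les\|\mathbf v_\theta-c_\theta\|_{H^3}^2+\|\mathbf F\|_{H^3}.
\end{gather*}
So the growth rate of $Z$ is controlled. Since $\vp_0\in H^4$, the value $Z(0)$ is bounded uniformly in $R$. Hence $Z$ is bounded on an interval $[0,T]$ that does not depend on $R$.

Along a subsequence $R\to0$, the functions $\vp$ converge in $C([0,T];C^2_{\rm loc})$. The flows then converge locally uniformly, and $f$ converges weakly to the transport of $f_0$ by the limiting flow. The limit is a regular solution.
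\end{proof}

\section{The Initial State}\label{a:data}

\begin{lemma}\label{l:data}
Let Assumption \ref{ass} hold.
\begin{enumerate}
\item[(i)] If $A$ is $A_F$ or $A_B$, then $\|(A-A_0)\psi_0\|\to0$, where $A_0$ is the value \eqref{values} for the pair $(f_0,|\vp_0\ra\la\vp_0|)$.
\item[(ii)] There are $\tilde\psi\in\mathscr H$ with $\|\tilde\psi-\psi_0\|\to0$ and $\limsup\la\tilde\psi,H\tilde\psi\ra/N\le E_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The expectations in (i) converge by assumption. The variances are $O(1/M)$ in a Slater determinant and $O(1/N)$ in a product state. This proves (i).

For (ii), define $w$ and $\tilde w$ as in Section \ref{s:prel}, but with the cutoff $\chi(\cdot/\ell)$ at the scale $\ell=\e^{5/2}$. Put
\[
\tilde\psi=\mathcal J\psi_0,\qquad\mathcal J=\prod_{i,j}\big(1-w(x_i-y_j)\big)\prod_{j<k}\big(1-\tilde w(y_j-y_k)\big).
\]
Since $\vp_0$ is bounded,
\[
\|\tilde\psi-\psi_0\|^2\les NM\|w\|_1+N^2\|\tilde w\|_1\les N\ell^2=\e .
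\]
As $M\ell\to\infty$, an integration by parts in the scattering equations gives
\begin{equation}\label{two}
\begin{aligned}
M\int\Big((1+\e)|\nabla w|^2+V_M(1-w)^2\Big)&\to g,\\
N\int\Big(2|\nabla\tilde w|^2+W_N(1-\tilde w)^2\Big)&\to g_B .
\end{aligned}
\end{equation}
Let $\rho_F=M^{-1}\gamma_F(0;x,x)$. It is bounded in $L^{5/3}$ by the Lieb--Thirring inequality, and it converges weakly to $\rho_0=\int f_0\,dv$.

For each particle we use $|\nabla\tilde\psi|\le|\nabla\psi_0|+|\nabla\mathcal J||\psi_0|$. We bound $|\nabla\mathcal J|$ by the sum of $|\nabla w|$ and $|\nabla\tilde w|$ over the pairs that contain this particle, and expand the square. In each potential term we bound $\mathcal J$ by the factor of that pair.

The terms $|\nabla\psi_0|^2$ give the kinetic part of $E_0$. By \eqref{two}, the terms that involve the square of a single pair gradient, together with the potentials, converge to $g\int\rho_0|\vp_0|^2+\frac{g_B}2\int|\vp_0|^4$.

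It remains to bound the cross terms. For a boson, put $q=(|x|^{-2}\1(|x|\le\ell))*(\rho_F+|\vp_0|^2)$. The two-particle density of a Slater determinant is at most the product of its one-particle densities. So the cross terms are
\[
\les\int q^2|\vp_0|^2+\int q\,|\vp_0||\nabla\vp_0| .
\]
They tend to zero, because $\|q\|_2\les\||x|^{-2}\1(|x|\le\ell)\|_{10/9}\to0$. For a fermion, the bosons are independent in $\psi_0$ and $\e N\|\nabla w\|_1\les\ell$. So the cross terms are $\les\ell^2+\ell\,\|\e\nabla_{x_1}\psi_0\|\to0$.
\end{proof}

\end{document}
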